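\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\epsilon}
\newcommand{\sm}{\setminus}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\orb}{\operatorname{orb}}
\newcommand{\Par}{\operatorname{Par}}

\begin{document}

\title{Shrinking pullbacks and rigidity in holomorphic dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Rigidity without a puzzle.}

Mostow's theorem on hyperbolic manifolds and Thurston's theorem on post-critically finite rational maps both say that topology determines conformal geometry. Lyubich and Minsky \cite{LM} connected the two by attaching a hyperbolic 3-lamination to a rational map. Their main application \cite[Theorem 9.1]{LM} concerns maps with no parabolic cycles and no recurrent critical points in the Julia set. Topologically conjugate maps of this kind are quasi-conformally conjugate. Latt\`es maps aside, they are M\"obius conjugate as soon as the conjugacy can be made conformal on the Fatou set. The same is conjectured for all rational maps.

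Recurrent critical points have since been admitted in two ways. The first keeps the recurrence so weak that all Julia points outside a thin set are conical, that is, pass to the large scale with bounded degree. This is the route of Przytycki--Rohde \cite{PR}, Ha\"\i ssinsky \cite{H} and Rivera-Letelier--Shen \cite{RS}; see also \cite{GS}. The second allows strong recurrence but needs a puzzle, cut out by curves running through the Fatou set. It has succeeded for finitely renormalizable polynomials \cite{AKLS,KS}, Cantor Julia sets \cite{Z,YZ} and Newton maps \cite{DS,RYZ}, and recently for certain Siegel polynomials \cite{DY} and parabolic maps \cite{GGP}. No such puzzle is known for a general rational map, whose Fatou set may well be empty.

In this paper we allow strong recurrence without being given a puzzle. Call a point {\em shrinking} if it has a neighborhood $W$ such that the largest diameter of a component of $f^{-n}(W)$ tends to zero. No rate is prescribed, and the degrees need not be bounded. Call $f$ {\em critically shrinking} if every recurrent critical point in its Julia set is shrinking. Our main result is Theorem \ref{rigidity}:

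\smallskip
{\em The rigidity theorem of Lyubich and Minsky holds for all critically shrinking rational maps. Such a map has no invariant line field on its Julia set, unless it is a flexible Latt\`es map.}
\smallskip

Parabolic cycles and persistently recurrent critical points are allowed, and the Julia set may be the whole sphere. The hypothesis is topological. It is equivalent to the following: there are no rotation domains, and every non-degenerate continuum in the Julia set has an iterate of definite size. It also holds when the Julia set contains only one recurrent critical point and that point is conical.

The theorem comes from a statement about {\em arbitrary} rational maps, Theorem \ref{localization}. Let $N(f)$ be the set of non-shrinking points of the Julia set. Then both the rigidity problem and the line field problem are decided on the orbits that converge to $N(f)$. This also transfers the rigidity of Feigenbaum polynomials to rational maps that contain them (Corollary \ref{little}). The argument runs as follows.

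\smallskip\noindent{\it Step 1: the non-shrinking set.} We sharpen Ma\~n\'e's theorem: $N(f)$ consists of the parabolic cycles and the $\omega$-limit sets of the recurrent critical points that are themselves non-shrinking.

\smallskip\noindent{\it Step 2: nice disks.} Around a shrinking recurrent critical point we build a disk whose boundary never comes back near it. This one disk replaces the puzzle.

\smallskip\noindent{\it Step 3: trichotomy.} Every Julia point is conical, or converges to $N(f)$, or lands in one of finitely many Cantor repellers.

\smallskip\noindent{\it Step 4: the pieces.} A conjugacy has bounded distortion at conical points. On a Cantor repeller it agrees with a quasi-conformal map, by the theorem of Kozlovski and van Strien on box mappings \cite{KS,CDKS}. That theorem, which rests on \cite{KSS,KL}, is the deep input of our proof.

\smallskip\noindent{\it Step 5: gluing.} A length--area argument combines these two kinds of information.

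\medskip
We do not prove the full conjecture. Maps with Cremer points or rotation domains, and infinitely renormalizable maps, are not critically shrinking. For them we only reduce the problem to the orbits converging to $N(f)$. In particular, the results of \cite{KSS,DY,Li} on such maps are not contained in ours.

\medskip
The paper is laid out as follows.

{\bf\S\ref{general}.} Shrinking points, conical points, and the blow-up at a conical point.

{\bf\S\ref{mane}.} Step 1, and equivalent forms of the hypothesis.

{\bf\S\ref{nice}.} Steps 2 and 3.

{\bf\S\ref{pieces}.} Steps 4 and 5, and the correction of a conjugacy on the Fatou set.

{\bf\S\ref{main}.} The rigidity and localization theorems.

{\bf\S\ref{further}.} Open problems.

{\bf\S\ref{appendix}.} An appendix stating the results we quote.

\section{Shrinking and conical points: general concepts}\label{general}

Throughout, $f$ is a rational map of degree $d\ge2$, with Julia set $J=J(f)$ and Fatou set $\Omega=\Omega(f)$. Its set of parabolic periodic points is $\Par$. A {\em conjugacy} is an orientation-preserving homeomorphism $h$ of the sphere with $h\circ f=g\circ h$, where $g$ is rational. A {\em disk} is a simply connected domain. Round disks are written $B(y,r)$ in the spherical metric and $\D(x,\rho)$ in the Euclidean one. Diameters are spherical, except in \S\ref{criterion section}.

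A {\em pullback of order $n$} of a connected set $W$ is a component of $f^{-n}(W)$. Its {\em degree} is the degree of $f^n$ on it. A {\em chain} is a sequence $W_0,W_1,\dots$ in which each set is a pullback of order one of the preceding set. Fix a small $\eps_0>0$, less than the distance between any two critical values. Then the pullbacks of order one of a disk of diameter less than $\eps_0$ are disks.

We put $\orb(c)=\{f^n(c):n\ge1\}$, and say that $c$ {\em approaches} $y$ if $y\in\overline{\orb(c)}$. By the classification of Fatou components, a Fatou point can approach a point of $J$ only if the latter is parabolic.

\subsection{Shrinking points}
Recall that $N=N(f)$ is the set of points of $J$ that are not shrinking. Shrinking of pullbacks, usually at all Julia points and at a prescribed rate, is a familiar condition; see \cite{PR,RS,HP}.

\begin{lemma}\label{basic}
\begin{enumerate}
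\item The set $N$ is compact, $f(N)\subset N$, and a conjugacy preserves the property of being shrinking.
\item Let $Y$ be a compact set of shrinking points. There are $\delta>0$ and $\theta_n\to0$ such that the pullbacks of order $n$ of $B(y,\delta)$, $y\in Y$, have diameter at most $\theta_n$. For each $\eps>0$, all pullbacks of all sufficiently small connected sets meeting $Y$ have diameter less than $\eps$.
\item The set $N$ contains the indifferent periodic points in $J$ and the boundaries of rotation domains.
\item A Fatou point which is neither attracting periodic nor in a rotation domain is shrinking.
\end{enumerate}
\end{lemma}

\begin{proof}
The shrinking points form an open, backward invariant set, and conjugacies are uniformly continuous. This gives (1). The first part of (2) follows by compactness. For the second part only finitely many orders remain to be checked, and for a fixed order small sets have small pullbacks.

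If a periodic point of $J$ is shrinking, a small disk around it has a univalent pullback along the cycle that is compactly contained in the disk. So the point is repelling. A small disk in a rotation domain has pullbacks of arbitrarily high order that nearly coincide with it. This proves (3).

A point as in (4) lies in a disk disjoint from all its forward images. The members of a chain of this disk are pairwise disjoint, so their degrees are bounded, and the Shrinking Lemma (\S\ref{appendix}) applies.
\end{proof}

\subsection{Conical points}
Let $\Lambda(r,D)$ be the set of $x\in J$ for which there are infinitely many {\em good times} $n$, meaning that the pullback of order $n$ of $B(f^n(x),r)$ containing $x$ has degree at most $D$. This is a forward invariant Borel set. The points of $\Lambda=\bigcup_{r,D}\Lambda(r,D)$ are called {\em conical}. (In \cite{LM} this set is called $\Delta_1$.)

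\begin{lemma}\label{good}
Given $r$ and $D$, there are $r_0>0$ and $\sigma_m\to0$ with the following property. Let $n$ be a good time of $x\in\Lambda(r,D)$, and let $W_n\ni x$ be the pullback of $B(f^n(x),r_0)$. Then $W_n$ is a disk of degree at most $D$, and $\diam f^{n-m}(W_n)\le\sigma_m$ for $0\le m\le n$.
\end{lemma}

\begin{proof}
Cover $J$ by finitely many disks $B(y_i,r/4)$ with $y_i\in J$. The Shrinking Lemma for the pairs $B(y_i,r/2)\Subset B(y_i,3r/4)$ gives $\sigma_m$, for any $r_0\le r/4$. Now decrease $r_0$ to deal with the finitely many orders $m$ for which $\sigma_m\ge\eps_0$. The whole chain then has diameters less than $\eps_0$, so it consists of disks.
\end{proof}

The next lemma is the standard blow-up argument; compare \cite[\S8]{LM} and \cite{H,Mc}.

\begin{lemma}\label{blowup}
Either $\Lambda$ has zero area, or some $\Lambda(r,D)$ has full area in the sphere. If the support of an invariant line field meets $\Lambda$ in a set of positive area, then $f$ is a flexible Latt\`es map.
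\end{lemma}

\begin{proof}
Let $x\in\Lambda(r,D)\cap\C$, and let $\varphi_n:(\D,0)\to(W_n,x)$ be Riemann maps. Up to normalization of the range, $f^n\circ\varphi_n$ is a Blaschke product of degree at most $D$ fixing $0$. So along a subsequence $f^n\circ\varphi_n$ converges to a map $\Phi$ onto some $B(y,r_0)$ with $y\in J$. We may assume that $(\varphi_n-x)/\varphi_n'(0)$ converges to a univalent map and that $\arg\varphi'_n(0)$ converges.

Suppose that $x$ is a density point of $\Lambda(r,D)$. By Koebe's theorem and forward invariance, $\Lambda(r,D)$ has full area in $B(y,r_0)$. The iterates of this disk cover the sphere except for at most two points, which gives the first claim.

Suppose that $x$ is a density point of the support of an invariant line field, and a point of approximate continuity of the field. In the limit, the pullback of the field by $\Phi$ equals the pullback of a constant field by a univalent map. Hence the field is holomorphic on an open subset of $J$, and McMullen's Lemma (\S\ref{appendix}) applies.
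\end{proof}

\section{The non-shrinking set.}\label{mane}

\subsection{A sharper form of Ma\~n\'e's theorem}
Ma\~n\'e's theorem \cite{Ma} gives shrinking at a non-parabolic Julia point that no recurrent critical point approaches. We use his induction over a Whitney family. The new point is that the induction survives unbounded branching at critical points that are themselves shrinking.

\begin{theorem}\label{sharp}
Let $y\in J\sm\Par$. Suppose that every critical point approaching $y$ is either shrinking, or else is conical and equal to $y$. Then $y$ is shrinking.
\end{theorem}

\begin{proof}
Choose the coordinate so that $y\in\C$. Given a Euclidean disk $\Delta_0$ centered at $y$, its {\em Whitney disks} are $\Delta(a)=\D(a,\frac14\dist(a,\partial\Delta_0))$, $a\in\Delta_0$. Each doubled disk $2\Delta(a)$ is covered by $M$ Whitney disks, where $M$ is an absolute constant. Let $C$ be the set of shrinking critical points approaching $y$. Fix $\eta>0$ such that the pullbacks of the disks $B(c,2\eta)$, $c\in C$, shrink uniformly.

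\smallskip\noindent{\it Univalent pullbacks.} Given $\eps'>0$, if $\Delta_0$ is small enough then
\begin{equation}\label{univ}
\diam\phi(\Delta(a))<\eps'\quad\text{for every univalent branch $\phi$ of any $f^{-n}$ on $2\Delta(a)$.}
\end{equation}
Otherwise there are offending branches $\phi_k$ of $f^{-n_k}$ on disks tending to $y$. They omit a fixed cycle of period at least 3. After rescaling their domains, a subsequence converges to a non-constant map. Hence their images contain a fixed disk $E$, on which $f^{n_k}\to y$. It follows that $n_k\to\infty$ and $E\subset\Omega$. Thus a Fatou point approaches $y$, which is impossible.

\smallskip\noindent{\it The conical case.} Suppose that $y$ is a conical critical point, and take $W_n$ from Lemma \ref{good}. The Distortion Lemma (\S\ref{appendix}) gives disks $\D(y,\rho_n)\subset W_n$ and a constant $\eps_1>0$, independent of $n$, such that
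\begin{equation}\label{core}
Z\ni y\text{ connected},\quad \diam f^n(Z)<\eps_1\quad\Longrightarrow\quad Z\subset\D(y,\rho_n/4).
\end{equation}
In this case we always take $\Delta_0=\D(y,\rho_n)$ for a large good time $n$, so that $\D(y,\rho_n/4)=\Delta(y)$. We claim that for connected $Z\ni y$ and $m\ge1$,
\begin{equation}\label{restart}
f^m(Z)\subset\Delta_0,\quad \diam f^i(Z)<\eps_1\ \ (1\le i\le m)\quad\Longrightarrow\quad Z\subset\Delta(y).
\end{equation}
If $m\ge n$, this is \eqref{core}. If $m<n$, then $f^n(Z)\subset f^{n-m}(W_n)$, a set of diameter at most $\sigma_m$. Since $f^m(y)\in W_n$ and $y$ is not periodic, $m$ is large when $n$ is. So $\sigma_m<\eps_1$, and \eqref{core} applies again.

\smallskip\noindent{\it Stability.} We show that for every small $\eps>0$ there is a disk $\Delta_0$ such that all pullbacks of its Whitney disks have diameter less than $\eps$.

Take $\eps<\min(\eps_0,\eta)$ so small that connected sets of diameter at most $M\eps$ have pullbacks of order one of diameter less than $\eta$. In the conical case require also $M\eps<\eps_1$. By Lemma \ref{basic}(2) there is $\eps'<\eps$ with this property: if a member of a chain has diameter less than $\eps'$ and the next member lies in $\bigcup_{c\in C}B(c,\eta)$, then all later members have diameter less than $\eps$. Choose $\Delta_0$ so that \eqref{univ} holds, and so that it misses the orbits of the critical points not approaching $y$.

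We use induction on the order $\ell$. Let $Z_0=\Delta(a),\dots,Z_\ell$ be a chain, and let $Z'_i\supset Z_i$ be the chain of $2\Delta(a)$. If $Z'_1,\dots,Z'_\ell$ contain no critical points, we are done by \eqref{univ}. Otherwise let $j\ge1$ be least such that $Z'_j$ contains a critical point $c$.

For $i<j$ the set $Z'_i$ is a univalent image of $2\Delta(a)$. The intersection of two round disks is connected, so $Z'_i$ is covered by $M$ pullbacks of order $i$ of Whitney disks. By induction $\diam Z'_i\le M\eps$. If $c\in C$, then $Z'_j\subset B(c,\eta)$. Also $\diam Z_{j-1}<\eps'$ by \eqref{univ}, so $\diam Z_\ell<\eps$. If $c\notin C$, then $c=y$ is conical, and $Z'_j\subset\Delta(y)$ by \eqref{restart}. Thus $Z_\ell$ lies in a pullback of $\Delta(y)$ of order $\ell-j$, and again $\diam Z_\ell<\eps$.

\smallskip\noindent{\it Shrinking.} Fix one such $\eps$ and $\Delta_0$. We show that the pullbacks of $\frac12\Delta(y)$ shrink. Given a small $\eps^*>0$, let $\Delta_0^*$ be the disk that the previous step provides for $\eps^*$. Let $n^*$ be its good time in the conical case, and let $n^*=1$ otherwise. Choose $q$ so that the pullbacks of order at least $q$ of the disks $B(c,\eta)$, $c\in C$, have diameter less than $\eps^*$.

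Let $Z_0=\Delta(y),\dots,Z_\ell$ be a chain. Its members have diameter less than $\eps$. Suppose that some $Z_j$ with $n^*\le j\le\ell-q$ contains a critical point $c$. If $c\in C$, then $Z_j\subset B(c,\eta)$. Otherwise $c=y$, and by \eqref{core} the set $Z_j$ lies in the central Whitney disk of $\Delta_0^*$. In both cases $\diam Z_\ell<\eps^*$. If there is no such $j$, then $Z_\ell$ has degree at most $d^{n^*+q}$. By the Shrinking Lemma, the pullbacks of $\frac12\Delta(y)$ inside it have diameter less than $\eps^*$ once $\ell$ is large.
\end{proof}

\begin{corollary}\label{N}
For every rational map, $N=\Par\cup\bigcup_c\omega(c)$, where $c$ runs over the recurrent critical points that belong to $N$.
\end{corollary}

\begin{proof}
The right side lies in $N$ by Lemma \ref{basic}. Let $y\in N\sm\Par$. By Theorem \ref{sharp}, a non-shrinking critical point $c_1$ approaches $y$, and $c_1\in J$. For the same reason a critical point $c_2\in N$ approaches $c_1$, and so on. Some $c$ occurs twice in this sequence. It is recurrent, and $y\in\omega(c)$.
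\end{proof}

\subsection{Critically shrinking maps}
Call a critical point $c$ {\em solitary} if no other critical point both approaches $c$ and is approached by $c$. Following Kato \cite{Ka}, call $f|J$ {\em continuum-wise expansive} if there is $r>0$ such that every non-degenerate continuum in $J$ has a forward image of diameter greater than $r$.

\begin{proposition}\label{equiv}
The following are equivalent.
\begin{itemize}
\item[(a)] The map $f$ is critically shrinking.
\item[(b)] $N=\Par$.
\item[(c)] There are no rotation domains, and $f|J$ is continuum-wise expansive.
\item[(d)] Every recurrent critical point in $J$ is either shrinking, or both solitary and conical.
\end{itemize}
\end{proposition}

\begin{proof}
Corollary \ref{N} shows that (a) and (b) are equivalent, and (a) trivially implies (d).

Assume (d), and suppose that (a) fails. Among the recurrent critical points in $N$, choose $c$ with $\omega(c)$ maximal under inclusion. It is solitary and conical. By Theorem \ref{sharp}, a critical point $c'\ne c$ in $N$ approaches $c$. By Corollary \ref{N}, $c'\in\omega(c'')$ for a recurrent critical point $c''\in N$. Then $\omega(c)\subset\omega(c'')$, so these sets are equal and $c$ approaches $c'$. This is a contradiction.

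Assume (b). There are no rotation domains by Lemma \ref{basic}(3). By the Leau--Fatou flower theorem, $\Par$ has an open neighborhood $O$ such that an orbit in $J$ which eventually stays in $O$ lands on $\Par$. Take $\delta$ from Lemma \ref{basic}(2) for $Y=J\sm O$. A non-degenerate continuum $E\subset J$ is uncountable, so one of its points visits $Y$ infinitely often. If all images of $E$ had diameter less than $\delta$, then $\diam E\le\theta_n$ for infinitely many $n$. Thus (c) holds.

Assume (c), with constant $r$. Let $y\in J\sm\Par$, and let $B$ be a closed disk about $y$ containing no attracting or parabolic periodic point. There are no arcs $E_k$, with diameters bounded below, and times $n_k\to\infty$ such that
$$f^{n_k}(E_k)\subset B\qquad\text{and}\qquad\diam f^j(E_k)\le r\quad(0\le j\le n_k).$$
Indeed, all images of a Hausdorff limit of such arcs have diameter at most $r$, so the limit contains a Fatou point. By equicontinuity the orbit of this point accumulates in $B$, which is impossible.

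It follows that all pullbacks of a small disk $B'\subset B$ about $y$ have diameter at most $r$. Otherwise, for a sequence of disks tending to $y$, we could take an arc of diameter $r$ in the first member of a chain that exceeds this size. Applying the same observation once more, we see that the pullbacks of $B'$ shrink. Thus (b) holds.
\end{proof}

\section{Nice disks and Cantor repellers.}\label{nice}

\subsection{Nice disks}
A disk $P$ is {\em nice} if $f^m(\partial P)\cap P=\emptyset$ for all $m\ge1$. If two pullbacks of a nice disk intersect, the one of higher order lies in the other. We will use a standard consequence.

\begin{lemma}\label{entry}
Let $P$ be a nice disk whose pullbacks are disks, and let $n\ge0$ be the first time that $x$ enters $P$. Then the pullback of order $n$ containing $x$ has degree at most $D_0=d^{2d-2}$.
\end{lemma}

\begin{proof}
Let $P_j\ni f^j(x)$ be the pullback of order $n-j$. If $P_i$ meets $P_j$ and $i<j$, then $P_i\subset P_j$, so $x$ enters $P$ at time $i+n-j<n$. Hence the $P_j$ are pairwise disjoint, and at most $2d-2$ of them contain a critical point.
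\end{proof}

Rivera-Letelier \cite{R} obtained nice sets as unions of pullbacks, under a metric hypothesis of backward contraction. Here a pullback of a small round disk may be much larger than the disk itself. We get around this by starting from a deep pullback and measuring sizes at the large scale.

\begin{lemma}\label{nice disk}
Let $c\in J$ be a shrinking recurrent critical point. There are arbitrarily small disks $c\in V\Subset\hat V$ such that
\begin{equation}\label{strong}
f^m(\partial V)\cap\hat V=\emptyset\qquad\text{for all }m\ge1.
\end{equation}
\end{lemma}

\begin{proof}
Choose $\rho$ so that the pullbacks of order $m\ge0$ of $B(c,\rho)$ have diameter at most $\theta_m<\eps_0$, where $\theta_m\to0$. Choose $m_0$ with $\theta_m<\rho/8$ for $m\ge m_0$. Take a large $n$ with $f^n(c)\in B(c,\rho/8)$. For $1/8\le t\le1$, let $W(t)\ni c$ be the pullback of order $n$ of $B(c,t\rho)$. These are compactly nested disks, and they are as small as we wish. Since $c$ is not periodic, we may assume that $f^m(W(1))\cap W(1)=\emptyset$ for $1\le m<m_0$.

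We claim that for a connected set $Z$, for $m\ge1$ and for $t\le7/8$,
\begin{equation}\label{key}
f^m(Z)\subset W(1),\quad Z\cap W(t)\ne\emptyset\quad\Longrightarrow\quad Z\subset W(t+1/8).
\end{equation}
Indeed, $m\ge m_0$, and $f^m$ maps $f^n(Z)$ into $B(c,\rho)$. So $f^n(Z)$ has diameter less than $\rho/8$, and it meets $B(c,t\rho)$.

Let $E_k=\bigcup_{m=0}^kf^{-m}(W(1/2))$, and let $V_k$ be the component of $E_k$ containing $c$. We show by induction that $V_k\subset W(5/8)$. The set $V_{k+1}$ is the union of $W(1/2)$ and the components $Z$ of $f^{-1}(E_k)$ that meet it. For such a $Z$, let $m\ge1$ be least such that $f^m(Z)$ meets $W(1/2)$. Then $f^m(Z)\subset E_k$, so $f^m(Z)\subset V_k\subset W(1)$. By \eqref{key}, $Z\subset W(5/8)$.

Thus $V_\infty=\bigcup V_k\subset W(5/8)$. It is a component of the backward invariant open set $E=\bigcup E_k$, so no iterate of $\partial V_\infty$ meets $E$. Let $\hat V\subset W(5/8)$ be the disk obtained by filling in the holes of $V_\infty$. Its boundary is a continuum contained in $\partial V_\infty$.

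The disk $\hat V$ is nice. For suppose that $f^m(\partial\hat V)$ meets $\hat V$, with $m\ge1$. This continuum misses $V_\infty$, so it lies in one of the holes, and hence in $\hat V$. Therefore $\partial\hat V$ lies in a pullback $Z$ of $\hat V$ of order $m$. As $Z$ and $\hat V$ are both small disks, $\hat V\subset Z$. But then $c\in Z$, and \eqref{key} gives $Z\subset W(1/4)$. This contradicts $W(1/2)\subset\hat V$.

Finally, let $k$ be the first return time of $c$ to $\hat V$, and let $V\ni c$ be the pullback of $\hat V$ of order $k$. By \eqref{key}, $V\subset W(1/4)\Subset\hat V$. For $1\le m<k$ the pullback $f^m(V)$ is disjoint from $\hat V$, and $f^k(\partial V)\subset\partial\hat V$. This gives \eqref{strong}.
\end{proof}

\subsection{The trichotomy}
A {\em Cantor repeller} of $f$ is a map $F:U\to V$ of the following kind. The range $V$ is a disk. The domain $U$ is a finite union of disjoint disks compactly contained in $V$, and on each of them $F$ is an iterate of $f$ mapping it properly onto $V$. The diameters of the components of $F^{-n}(V)$ tend to zero. Its non-escaping set $K(F)=\bigcap F^{-n}(V)$ is compact and totally disconnected. It may contain recurrent critical points.

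\begin{theorem}\label{trichotomy}
Every rational map has finitely many Cantor repellers $F_i$ such that each $x\in J$ is conical, or lands in some $K(F_i)$, or satisfies $\omega(x)\subset N$.
\end{theorem}

We first locate the limit points of a non-conical orbit.

\begin{lemma}\label{approach}
Let $x\in J$ be non-conical, and let $y\in\omega(x)\sm N$. Then some critical point in $\omega(x)\sm N$ approaches $y$.
\end{lemma}

\begin{proof}
There are $j_0$ and $\eps>0$ such that for $j\ge j_0$ the point $f^j(x)$ is at distance more than $\eps$ from the critical points outside $\omega(x)$. Suppose that no critical point in $\omega(x)$ approaches $y$. Choose $B(y,2r)$ missing the orbits of these points, with all pullbacks of diameter less than $\eps$. Whenever $n>j_0$ and $f^n(x)\in B(y,r)$, this disk pulls back univalently to $f^{j_0}(x)$. So $x\in\Lambda(r,d^{j_0})$, a contradiction. A point approaching $y$ cannot lie in $N$, because $N$ is closed and forward invariant.
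\end{proof}

\begin{proof}[Proof of Theorem \ref{trichotomy}]
For each recurrent critical point $c\in J\sm N$, fix $V\Subset\hat V$ as in Lemma \ref{nice disk}. Take $\hat V$ inside a much larger disk about $c$ whose pullbacks shrink and have diameter less than $\eps_0$. We also require that $\hat V$ miss the orbits of the critical points not approaching $c$.

The points of $V$ that return to $V$ are partitioned into {\em return domains}. Each of these is a pullback of $V$. By \eqref{strong} it is compactly contained in $V$, and it is nice, since its boundary never enters $V$ at a positive time. Consider the critical points that visit only finitely many return domains, and let $\mathcal U$ be the finite family of domains they visit. If $\mathcal U$ is not empty, the first return map restricted to these domains is a Cantor repeller $F_c$. We show that these repellers have the required property.

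Let $x$ be non-conical, with $\omega(x)\not\subset N$. Apply Lemma \ref{approach} repeatedly until a critical point occurs twice. This gives a recurrent critical point $c\in\omega(x)\sm N$. Let $V$ be its disk. The orbit of $x$ visits $V$ infinitely often.

\smallskip\noindent{\it A single return has room to spare.} Every critical point $c'$ whose orbit meets $\hat V$ approaches $c$. So it enters $V$ at some time $\tau(c')\ge1$. Let $\tau$ be the largest of these times. Choose $\eps<\eps_0$ so that $f^{\tau(c')}(B(c',\eps))\subset V$ for all such $c'$. Choose $r$ so that each disk $B(w,r)$ with $w\in V$ lies in $\hat V$, and all its pullbacks have diameter less than $\eps$.

Let $z\in V$ have first return time $k$. Pull back $B(f^k(z),r)$ along the orbit of $z$. If the pullback around $f^t(z)$, $0\le t<k$, contains a critical point $c'$, then $f^{t+\tau(c')}(z)\in V$, so $t\ge k-\tau$. Hence the pullback around $z$ has degree at most $d^\tau$. By \eqref{strong} it misses $\partial V$, so it lies in $V$.

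\smallskip\noindent{\it The point $x$ visits only finitely many return domains.} Let $U$ be a return domain visited by $x$, for the first time at time $n$. Let $n'<n''$ be the next two times at which $x$ visits $V$. Pull back $B(f^{n''}(x),r)$ along the orbit. At time $n'$ we get a subset of $V$, with degree at most $d^\tau$. The pullback of $V$ from time $n'$ to time $n$ is $U$, and it has degree at most $dD_0$, by Lemma \ref{entry} applied to $f^{n+1}(x)$. The pullback of $U$ from time $n$ to time $0$ has degree at most $D_0$, by the same lemma. Infinitely many domains $U$ would therefore give $x\in\Lambda(r,d^{\tau+1}D_0^2)$.

\smallskip\noindent{\it Eventually these domains belong to $\mathcal U$.} Let $U_1,\dots,U_s$ be the domains that $x$ visits infinitely often. Suppose that $y\in\omega(x)$ is a limit of points of the orbit lying in $U_i$, and let $m$ be the return time of $U_i$. Then $f^m(y)\in\bigcup_j\overline{U_j}\subset V$. Since $f^m(\partial U_i)\subset\partial V$, we get $y\in U_i$. Consequently $\omega(x)\cap V\subset\bigcup_j U_j$, and each $U_i$ contains a point $y_i\in\omega(x)$.

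By Lemma \ref{approach}, a critical point $c_i\in\omega(x)$ approaches $y_i$. Its orbit stays in $\omega(x)$, so it visits only finitely many return domains, and $U_i$ is one of them. Thus $U_i\in\mathcal U$ for all $i$, and $x$ lands in $K(F_c)$.
\end{proof}

\section{Quasi-conformal pieces and their gluing.}\label{pieces}

\subsection{A criterion}\label{criterion section}
In this subsection $h$ is an orientation-preserving homeomorphism of $\C$, diameters are Euclidean, and $|\cdot|$ denotes the area of a set. A point $x$ is {\em $H$-round} if there are arbitrarily small closed disks $\Delta$ centered at $x$ with
$$(\diam h(\Delta))^2\le H\,|h(\Delta)|.$$
We say that $h$ is {\em locally $K$-quasi-conformal on a set $Y$} if each point of $Y$ has a neighborhood $O$ carrying a $K$-quasi-conformal map that agrees with $h$ on $Y\cap O$.

The following is a variant of the criteria of Heinonen--Koskela \cite{HK} and Kallunki--Koskela \cite{KK}; see also \cite{KSS,N}. The sets $Y_j$ need not be open, and their union may be dense and of positive area.

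\begin{lemma}\label{criterion}
Suppose that $\C=A\cup E\cup\bigcup_{j\ge1}Y_j$, where:
\begin{itemize}
\item every point of $A$ is $H$-round for some $H$, and almost every point of $A$ is $H_0$-round;
\item $E$ has $\sigma$-finite length;
\item the $Y_j$ are Borel sets on which $h$ is locally $K$-quasi-conformal, with a common $K$.
\end{itemize}
Then $h$ is quasi-conformal.
\end{lemma}

\begin{proof}
After subdividing, we may assume that the $Y_j$ are disjoint and that $h=\phi_j$ on $Y_j$, where $\phi_j$ is $K$-quasi-conformal on a neighborhood of $Y_j$. Write $A=\bigcup_{k\ge0}A_k$, where $A_k$ consists of $H_k$-round points and $|A_k|=0$ for $k\ge1$. Let $Q$ be a closed square of side $t$, parallel to the axes, and let $I_y$ be its horizontal segments. We claim that
\begin{equation}\label{length-area}
\int\diam h(I_y)\,dy\le C\,t\,|h(Q)|^{1/2},\qquad C=C(H_0,K).
\end{equation}

Fix $\eps>0$ and a bounded open set $Q'\supset Q$. Choose open sets $O_k$ with $A_k\cap Q\subset O_k\subset Q'$, and with $H_k|O_k|\le4^{-k}\eps^2$ for $k\ge1$. By the Besicovitch covering theorem, $A_k\cap Q$ has a countable cover $\mathcal B_k$ by disks in $O_k$ as in the definition of roundness, with overlap bounded by an absolute constant. Their images have the same overlap. So the Cauchy--Schwarz inequality gives, with an absolute constant $C_1$,
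$$\sum_{\Delta\in\mathcal B_k}\diam\Delta\cdot\diam h(\Delta)\le C_1\bigl(H_k\,|O_k|\,|h(Q')|\bigr)^{1/2}.$$

For almost every $y$, the segment $I_y$ meets $E$ in a countable set, and every $\phi_j$ is locally absolutely continuous along it. The diameter of a connected set is at most its one-dimensional Hausdorff content. Hence
$$\diam h(I_y)\le\sum_k\ \sum_{\Delta\in\mathcal B_k,\ \Delta\cap I_y\ne\emptyset}\diam h(\Delta)+\sum_j\int_{I_y\cap Y_j}|\partial_x\phi_j|\,dx.$$
The integral in $y$ of the first term is at most $C_1\bigl((H_0|Q'|)^{1/2}+\eps\bigr)|h(Q')|^{1/2}$. Since $|\partial_x\phi_j|^2\le K\operatorname{Jac}\phi_j$ and the sets $\phi_j(Y_j)=h(Y_j)$ are disjoint, the integral of the second is at most $t(K|h(Q)|)^{1/2}$. Letting $\eps\to0$ and $Q'\downarrow Q$ proves \eqref{length-area}. The same holds for vertical segments.

Let $h_t(z)$ be the mean of $h$ over the square $Q_t(z)$ of side $t$ centered at $z$, and let $\nu$ be the measure $X\mapsto|h(X)|$. By \eqref{length-area}, both partial derivatives of $h_t$ satisfy
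$$|\partial h_t(z)|^2\le C^2\,\nu(Q_t(z))/t^2.$$
The right side is bounded in $L^1_{\rm loc}$ as $t\to0$, so $h\in W^{1,2}_{\rm loc}$. By the Gehring--Lehto theorem $h$ is differentiable almost everywhere, and at such points $\nu(Q_t(z))/t^2\to\operatorname{Jac}h(z)$. Thus $\|Dh\|^2\le2C^2\operatorname{Jac}h$ almost everywhere.
\end{proof}

Conical points are round, as in \cite{PR,H}.

\begin{lemma}\label{round}
Let $h$ be a conjugacy fixing $\infty$. Then all points of $\Lambda(r,D)\cap\C$ are $H$-round, for some $H=H(r,D,h)$.
\end{lemma}

\begin{proof}
Take $r_0$ from Lemma \ref{good}, and $t=t(1/2,D)$ from the Distortion Lemma. By uniform continuity there are $s>s_1>0$ and $r_1\le r_0$ such that, for all $y$,
$$B(hy,s_1)\subset h(B(y,tr_1)),\qquad h(B(y,r_1))\subset B(hy,s/2),\qquad B(hy,s)\subset h(B(y,r_0)).$$
Let $n$ be a large good time of $x$, and put $y=f^n(x)$. By the Distortion Lemma, there is a closed disk $\Delta$ centered at $x$ lying between the pullbacks of $B(y,tr_1)$ and of $B(y,r_1)$. So $h(\Delta)$ lies between the pullbacks under $g^n$ of $B(hy,s_1)$ and of $B(hy,s/2)$. The pullback of $B(hy,s)$ is contained in $h(W_n)$, so it is a disk of degree at most $D$. By the Distortion Lemma for $g^n$, the set $h(\Delta)$ lies between two concentric disks with bounded ratio of radii.
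\end{proof}

\subsection{Cantor repellers}

\begin{proposition}\label{repeller}
Let $F:U\to V$ be a Cantor repeller of $f$. Then $K(F)$ carries no invariant line field, and every conjugacy $h$ agrees on $K(F)$ with a quasi-conformal map defined near $K(F)$.
\end{proposition}

\begin{proof}
The map $G=h\circ F\circ h^{-1}$ is a Cantor repeller of $g$. The critical orbits of $F$ have only a finite set $Z$ of points outside $U$.

We first smooth the boundaries. Take a closed annulus $A\subset V$ surrounding $\overline U\cup Z$, with a smooth core curve $\gamma$. By an isotopy supported in $A$, make $h$ a diffeomorphism near $\gamma$. The components of the sets $F^{-n}(A)$, $n\ge0$, are pairwise disjoint annuli covering $A$, and their diameters tend to zero. Lift the isotopy to all of them. The result is a conjugacy between $F$ and $G$ which equals $h$ on $K(F)$ and is a diffeomorphism near $\gamma$ and its preimages. We call it $h$ again. Replace $V$ by the disk bounded by $\gamma$, and $U$ by its preimage. This changes neither $K(F)$ nor $Z$.

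Now $F$ and $G$ are box mappings with smooth boundaries, and the Box Mapping Theorem (\S\ref{appendix}) applies to them. Its first part gives the statement on line fields.

Put $X=\overline V\sm U$. Choose a quasi-conformal map $H:\overline V\to h(\overline V)$ which agrees with $h$ on $\partial X\cup Z$ and at the critical points, and which is isotopic to $h$ on $X$ relative to $\partial X\cup Z$. Then $F$ and $G$ are combinatorially equivalent with respect to $H$. So there is a quasi-conformal conjugacy $\phi$ between them with $\phi=H$ on $X$.

We show by induction that $\phi=h$ on $F^{-n}(\partial V)$. This is true for $n=0$ and $n=1$. Let $X'$ be a component of $F^{-n}(X)$, and suppose that $\phi=h$ on its outer boundary. The critical values of $F^n$ in $X$ belong to $Z$. So the isotopy from $h|X$ to $H|X$ lifts to an isotopy of $h|X'$ relative to $\partial X'$. It ends at a lift of $H|X$ which agrees with $\phi$ on the outer boundary, and therefore on all of $X'$. Hence $\phi=h$ on the inner boundary curves too.

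The components of $F^{-n}(V)$ shrink, so their boundaries accumulate at every point of $K(F)$. Thus $\phi=h$ on $K(F)$.
\end{proof}

\subsection{The Fatou set}
For attracting basins the next lemma is well known \cite{LM,MS}. At a parabolic point some care is needed, since recurrent critical orbits may accumulate there.

\begin{lemma}\label{fatou}
Suppose that $f$ has no rotation domains, and that the non-periodic points landing on $\Par$ are shrinking. Let $h$ be a conjugacy.
\begin{enumerate}
\item Let $h_t:\Omega(f)\to\Omega(g)$, $0\le t\le1$, be an isotopy through maps conjugating $f$ to $g$, with $h_0=h$. Then $h_1$ and $h|J$ together form a conjugacy on the sphere.
\item There is such an isotopy with $h_1$ quasi-conformal.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) It suffices to show that the diameter of the {\em track} $\{h_t(z)\}_{t}$ tends to zero as $z\to J$. Passing to an iterate, we may assume that all attracting and parabolic periodic points, and all attracting directions, are fixed.

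Consider an attracting direction at a parabolic point $p$. For large $L$, the inverse $\psi_f$ of the Fatou coordinate is univalent near the closure of
$$\Pi_L=\{\operatorname{Re}w>L\}\cup\{|\operatorname{Im}w|>L\},$$
and $\psi_f(w)\to p$ as $w\to\infty$ in $\Pi_L$. In Fatou coordinates, $h_t$ induces an isotopy $\hat h_t$ of $\C$ commuting with $w\mapsto w+1$. Thus $\hat h_t(w)-w$ is bounded on horizontal strips, and $|\operatorname{Im}\hat h_t(w)|\to\infty$ as $|\operatorname{Im}w|\to\infty$, uniformly in $t$. So for large $L$ the map $\psi_g\circ\hat h_t$ is defined on $\overline{\Pi_L}$. It equals $h_t\circ\psi_f$, because both maps lift $\hat h_t$ and they agree far to the right. Hence the tracks shrink to a point as $z\to p$ in the closure of the petal $\psi_f(\Pi_L)$.

Let $P$ be the union of these petals and of small forward invariant disks around the attracting points. Let $T$ be the closure of $f^{-1}(P)\sm P$. Since $(\Pi_L-1)\sm\Pi_L$ is bounded, $T$ contains no parabolic periodic point. It consists of non-periodic Fatou points and non-periodic preimages of parabolic points.

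Put $h_t=h$ on $J$. By the previous paragraph and lifting, $(t,z)\mapsto h_t(z)$ is continuous for $z\in f^{-n}(\overline P)$, for each $n$. So the tracks of the points of $T$ fill a compact set. By Lemma \ref{basic} this set consists of shrinking points of $g$; let $\delta$ and $\theta_n$ be its constants. Each of these tracks splits into at most $M$ arcs of diameter less than $\delta$, for some fixed $M$. The track of a point of $f^{-n}(T)$ is a lift of one of them, so its diameter is at most $M\theta_n$. Every Fatou point lies in $P$ or in some $f^{-n}(T)$, and (1) follows.

(2) In a geometrically attracting or parabolic basin, $h$ descends to a homeomorphism of the quotient torus or cylinder. Compactify the cylinder by adding its two ends. Isotope this homeomorphism to a diffeomorphism, relative to the ends and to the finitely many points representing critical orbits.

Near a superattracting point, $h$ has the form $(s,\theta)\mapsto(a(s),\theta+b(s))$ in logarithmic B\"ottcher coordinates \cite{MS}. On a fundamental interval, replace $a$ and $b$ by piecewise linear functions with the same values at the endpoints and at the levels of the critical grand orbits. Extend them equivariantly, and interpolate linearly in $t$.

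In each case the isotopy is stationary on the critical grand orbits, so it lifts to the whole basin. The lifts are taken under holomorphic maps, so $h_1$ has bounded dilatation.
\end{proof}

\section{Localization and rigidity}\label{main}

\subsection{Rigidity}

\begin{theorem}\label{rigidity}
Let $f$ be a rational map of degree at least two whose recurrent critical points in the Julia set are all shrinking. Let $h$ be a conjugacy from $f$ to a rational map $g$.
\begin{enumerate}
\item There is a quasi-conformal conjugacy that agrees with $h$ on $J(f)$.
\item Unless $f$ is a flexible Latt\`es map, $J(f)$ carries no invariant line field.
\item If $h$ is isotopic on the Fatou set, through conjugacies, to a conformal map, then $h$ agrees on $J(f)$ with a M\"obius conjugacy, with the same exception.
\end{enumerate}
In particular, if $J(f)$ is the whole sphere and $f$ is not a flexible Latt\`es map, then $h$ is M\"obius.
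\end{theorem}

For an arbitrary rational map, put
$$S(f)=\{x\in J\sm\Lambda:\ \omega(x)\subset N(f)\}.$$

\begin{theorem}\label{localization}
Let $f$ be any rational map of degree at least two.
\begin{enumerate}
\item Unless $f$ is a flexible Latt\`es map, every invariant line field on $J(f)$ is supported on $S(f)$.
\item Let $h$ be a conjugacy that is quasi-conformal on the Fatou set. Suppose that all points of $S(f)$, outside a set of $\sigma$-finite length, land in a Borel set $X$ on which $h$ is locally $K$-quasi-conformal. Then $h$ is quasi-conformal.
\end{enumerate}
\end{theorem}

\subsection*{Remarks.}
One may take for $X$ the set of Julia points whose orbits stay in any given neighborhood of $N(f)$. The condition on $X$ is then necessary as well as sufficient.

The hypothesis of Theorem \ref{rigidity} is vacuous for the maps of \cite{LM}. It holds for the Collet--Eckmann maps of \cite{PR} and the backward contracting maps of \cite{RS}, whose pullbacks shrink at a definite rate. By Proposition \ref{equiv}(c), it holds for Cantor Julia sets. It also holds for the finitely renormalizable polynomials of \cite{KS}, whose puzzle pieces shrink to points. We do not reprove the last two cases, since the theorem of \cite{KS} is an ingredient here.

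The closest result for general rational maps is Ha\"\i ssinsky's \cite{H}, which needs the non-conical set to be small. In Theorem \ref{rigidity} nothing is assumed about its size. The plan of confining strong recurrence to a box mapping follows Drach and Schleicher \cite{DS}, who obtained the box mapping from a puzzle.

\begin{proof}[Proof of Theorem \ref{localization}]
By Theorem \ref{trichotomy}, the sphere is the union of $\Omega$, $\Lambda$, $S(f)$ and the sets $f^{-n}(K(F_i))$, $n\ge0$. Part (1) now follows from Lemma \ref{blowup} and Proposition \ref{repeller}.

For (2), normalize $f$ and $g$ so that $h(\infty)=\infty$. By Proposition \ref{repeller}, $h$ is locally $K$-quasi-conformal on each of the finitely many sets $K(F_i)$, after increasing $K$. The same is true on $\Omega$ and on $X$.

This property passes to preimages. Suppose that $z$ is not a critical point of $f^n$, and that $\phi$ agrees with $h$ on a set $Y$ near $f^n(z)\in Y$. Take the branch of $g^{-n}$ that sends $h(f^n(z))$ to $h(z)$. Then $g^{-n}\circ\phi\circ f^n$ agrees with $h$ on $f^{-n}(Y)$ near $z$, and it has the same dilatation as $\phi$.

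Now apply Lemma \ref{criterion}. Let the $Y_j$ be $\Omega$ and the iterated preimages of $X$ and of the $K(F_i)$, with the precritical points removed. Let $E$ consist of the precritical points and the exceptional part of $S(f)$. Let $A=\Lambda\cap\C$. Its points are round by Lemma \ref{round}, with a uniform constant almost everywhere by Lemma \ref{blowup}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigidity}]
By Proposition \ref{equiv}, $N=\Par$ and there are no rotation domains. A Julia orbit converging to a parabolic cycle lands on it, so $S(f)$ is countable. Part (2) follows from Theorem \ref{localization}(1).

Lemma \ref{fatou} applies, and gives a conjugacy that equals $h$ on $J$ and is quasi-conformal on $\Omega$. By Theorem \ref{localization}(2), with $X=\emptyset$, it is quasi-conformal. This proves (1).

In case (3) the same argument gives a quasi-conformal conjugacy that is conformal on $\Omega$. Its Beltrami coefficient is invariant and supported on $J$, so it vanishes by (2).
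\end{proof}

\subsection{Little Julia sets}

\begin{corollary}\label{little}
Suppose that $f$ has no rotation domains, and that $N\sm\Par$ is covered by finitely many disjoint filled Julia sets $K_j$ of polynomial-like restrictions of an iterate $f^p$. Suppose that the $K_j$ contain no parabolic periodic points.

If $h$ agrees on each $K_j\cap J$ with a quasi-conformal map defined nearby, then conclusion {\rm(1)} of Theorem \ref{rigidity} holds. If moreover no $K_j\cap J$ carries an $f^p$-invariant line field, then {\rm(2)} and {\rm(3)} hold. Both assumptions are satisfied, for every $h$, when the restrictions are quadratic-like and infinitely renormalizable of bounded type.
\end{corollary}

\begin{proof}
We may assume that $f^p$ fixes the points of $\Par$. The $K_j$ and the points of $\Par$ are disjoint compact $f^p$-invariant sets. So the $f^p$-orbit of a point of $S(f)$ converges to one of them, and then it lands in that set. No preimage of a parabolic point lies in a $K_j$, so Lemma \ref{fatou} applies. Now repeat the previous proof with $X=J\cap\bigcup K_j$.

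In the quadratic case, straighten the restriction and its image under $h$. We get a conjugacy $\chi$ between quadratic polynomials $P$ and $Q$ near their Julia sets. It induces an orientation-preserving homeomorphism of the circle of prime ends that commutes with angle doubling, and this must be the identity. So $\chi$ sends the landing point of each external ray to the landing point of the ray with the same angle. Thus $P$ and $Q$ have the same combinatorics.

By the theorem of Dudko and Lyubich (\S\ref{appendix}), $P=Q$. Then $\chi$ fixes a dense subset of $J(P)$, and hence all of it. So $h|K_j$ is a composition of straightening maps. An invariant line field would deform $P$ within its combinatorial class, which the same theorem forbids.
\end{proof}

\section{Further program}\label{further}

{\it 1. The full conjecture.} What remains are the non-shrinking recurrent critical points. Is each of them either infinitely renormalizable or attached to an irrational rotation, as for Cremer points, rotation domains and the Herman curves of \cite{Li}? A positive answer would identify the critically shrinking maps with the finitely renormalizable maps free of rotation.

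{\it 2. Several conical critical points.} Can the word ``solitary'' be dropped from Proposition \ref{equiv}(d)? Our induction needs the critical points that approach one another to reach the large scale at compatible times.

{\it 3. Localization to $N(f)$ itself.} In Theorem \ref{localization}, is it enough that $h$ be isotopic to a quasi-conformal map relative to $N(f)$? This should bring in Siegel disks of bounded type for arbitrary rational maps.

{\it 4. Laminations.} Which property of the hyperbolic 3-lamination of \cite{LM} corresponds to $N(f)=\Par$? It must be weaker than compactness of the convex core.

\section{Appendix: Background material}\label{appendix}

We use the classical theory of Fatou components and Fatou coordinates as in \cite{Mi}. A {\em flexible Latt\`es map} is a rational map double covered by an integral torus endomorphism. A line field is always measurable and supported on a set of positive area.

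\medskip\noindent{\bf Shrinking Lemma} \cite[Appendix 2]{LM}. {\it Let $W$ be a disk not contained in a rotation domain, let $W'\Subset W$ be connected, and let $D\ge1$. Consider the pullbacks of $W'$ of order $n$ that lie in pullbacks of $W$ of degree at most $D$. Their diameters tend to zero uniformly as $n\to\infty$.}

\medskip\noindent{\bf Distortion Lemma.} {\it Let $W\subset\C$ be a bounded disk and let $r\le1$. Let $\Phi:W\to B(y,r)$ be a proper holomorphic map of degree at most $D$ with $\Phi(x)=y$. Let $W(t)\ni x$ be the component of $\Phi^{-1}(B(y,tr))$. There is $\rho>0$ with $\D(x,\rho)\subset W$ such that:
\begin{itemize}
\item for each $\kappa>0$ there is $t=t(\kappa,D)>0$ with $W(t)\subset\D(x,\kappa\rho)$;
\item for each $t\le1/2$ there is $C=C(t,D)$ with $\D(x,\rho/C)\subset W(t)\subset\D(x,C\rho)$.
\end{itemize}}

This is standard (compare \cite{PR}). Let $\varphi:(\D,0)\to(W,x)$ be a Riemann map, and put $\rho=|\varphi'(0)|/4$. After normalizing the range, $\Phi\circ\varphi$ is a Blaschke product of degree at most $D$ vanishing at $0$. The set where its modulus is less than $t$ contains $\D(0,t)$, and it is covered by the pseudo-hyperbolic disks of radius $t^{1/D}$ about the zeros. Koebe's theorem gives the rest.

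\medskip\noindent{\bf McMullen's Lemma} \cite[Lemma 3.16]{Mc}. {\it If an invariant line field is holomorphic on a non-empty open subset of $J(f)$, then $f$ is a flexible Latt\`es map.} Here ``holomorphic'' means locally the pullback of a constant field by a holomorphic map.

\medskip\noindent{\bf Box Mapping Theorem} (\cite[Theorem 1.5]{KS}; in this form \cite[Theorem 6.1]{CDKS}, see also \cite[Theorem 6.5]{DS}). {\it Let $F:U\to V$ and $G:\tilde U\to\tilde V$ be non-renormalizable, dynamically natural complex box mappings.
\begin{enumerate}
\item If every puzzle piece contains an open set disjoint from $K(F)$, then $K(F)$ carries no invariant line field.
\item Let $H:V\to\tilde V$ be quasi-conformal, extending to a homeomorphism of the closures, with $H(U)=\tilde U$ and $G\circ H=H\circ F$ on $\partial U$. If $F$ and $G$ are combinatorially equivalent with respect to $H$, then they are conjugate by a quasi-conformal map that agrees with $H$ on $V\sm U$.
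\end{enumerate}}

We apply this only to Cantor repellers for which $V$ and the components of $U$ are smooth Jordan disks with the latter having disjoint closures. These are complex box mappings, and their puzzle pieces are the components of the sets $F^{-n}(V)$. They satisfy the hypotheses for the following reasons.

Since $K(F)$ is totally disconnected, no iterate has a polynomial-like restriction with connected filled Julia set. That is, $F$ is non-renormalizable. Since the pieces shrink, all cycles are repelling. Two of the three conditions for naturality (no permuted components, and orbits returning well inside $V$) hold because $U$ has finitely many components, all compactly contained in $V$. The third says that the points of $K(F)$ whose orbits avoid a neighborhood of the critical points have zero area. Such a point lies in arbitrarily small pieces mapped onto $V$ with bounded degree, so it is not a density point of the nowhere dense compact set $K(F)$.

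Combinatorial equivalence means that $H$ matches the critical points and the post-critical points outside $U$, and that corresponding critical orbits have the same itineraries. Itineraries are recorded by lifting a family of arcs in $\overline V\sm U$ that avoid the post-critical points and join a point of $\partial V$ to its preimages. The condition holds when $H$ is a topological conjugacy. It is unaffected by an isotopy of $H$ on $\overline V\sm U$ relative to the boundary and the post-critical points.

\medskip\noindent{\bf Rigidity of Feigenbaum polynomials} (Dudko--Lyubich \cite{DL}). {\it An infinitely renormalizable polynomial $z^2+c$ of bounded type is the only member of its combinatorial class.} This is used only for the last assertion of Corollary \ref{little}.

\begin{thebibliography}{CDKS}

\bibitem[AKLS]{AKLS} A.~Avila, J.~Kahn, M.~Lyubich and W.~Shen, {\em Combinatorial rigidity for unicritical polynomials}, Ann. of Math. {\bf 170} (2009).

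\bibitem[CDKS]{CDKS} T.~Clark, K.~Drach, O.~Kozlovski and S.~van Strien, {\em The dynamics of complex box mappings}, Arnold Math. J. {\bf 8} (2022); arXiv:2105.08654.

\bibitem[DS]{DS} K.~Drach and D.~Schleicher, {\em Rigidity of Newton dynamics}, Adv. Math. {\bf 408} (2022); arXiv:1812.11919.

\bibitem[DY]{DY} K.~Drach and J.~Yang, {\em Rigidity of bounded-type Siegel polynomials}, arXiv:2511.21246.

\bibitem[DL]{DL} D.~Dudko and M.~Lyubich, {\em MLC at Feigenbaum points}, arXiv:2309.02107.

\bibitem[GGP]{GGP} N.~Gao, Y.~Gao and W.~Peng, {\em Rigidity of simple parabolic maps}, arXiv:2608.22328.

\bibitem[GS]{GS} J.~Graczyk and S.~Smirnov, {\em Non-uniform hyperbolicity in complex dynamics}, Invent. Math. {\bf 175} (2009).

\bibitem[H]{H} P.~Ha\"\i ssinsky, {\em Rigidity and expansion for rational maps}, J. London Math. Soc. {\bf 63} (2001).

\bibitem[HP]{HP} P.~Ha\"\i ssinsky and K.~Pilgrim, {\em Coarse expanding conformal dynamics}, Ast\'erisque {\bf 325} (2009).

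\bibitem[HK]{HK} J.~Heinonen and P.~Koskela, {\em Definitions of quasiconformality}, Invent. Math. {\bf 120} (1995).

\bibitem[KL]{KL} J.~Kahn and M.~Lyubich, {\em The quasi-additivity law in conformal geometry}, Ann. of Math. {\bf 169} (2009).

\bibitem[KK]{KK} S.~Kallunki and P.~Koskela, {\em Exceptional sets for the definition of quasiconformality}, Amer. J. Math. {\bf 122} (2000).

\bibitem[Ka]{Ka} H.~Kato, {\em Continuum-wise expansive homeomorphisms}, Canad. J. Math. {\bf 45} (1993).

\bibitem[KSS]{KSS} O.~Kozlovski, W.~Shen and S.~van Strien, {\em Rigidity for real polynomials}, Ann. of Math. {\bf 165} (2007).

\bibitem[KS]{KS} O.~Kozlovski and S.~van Strien, {\em Local connectivity and quasi-conformal rigidity of non-renormalizable polynomials}, Proc. London Math. Soc. {\bf 99} (2009); numbering as in arXiv:math/0609710.

\bibitem[Li]{Li} W.~R.~Lim, {\em Rigidity of J-rotational rational maps and critical quasicircle maps}, arXiv:2308.07217.

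\bibitem[LM]{LM} M.~Lyubich and Y.~Minsky, {\em Laminations in holomorphic dynamics}, J. Differential Geom. {\bf 47} (1997), 17--94.

\bibitem[Ma]{Ma} R.~Ma\~n\'e, {\em On a theorem of Fatou}, Bol. Soc. Brasil. Mat. {\bf 24} (1993).

\bibitem[Mc]{Mc} C.~McMullen, {\em Complex dynamics and renormalization}, Ann. of Math. Studies {\bf 135}, Princeton, 1994.

\bibitem[MS]{MS} C.~McMullen and D.~Sullivan, {\em Quasiconformal homeomorphisms and dynamics III}, Adv. Math. {\bf 135} (1998).

\bibitem[Mi]{Mi} J.~Milnor, {\em Dynamics in one complex variable}, 3rd ed., Princeton, 2006.

\bibitem[N]{N} D.~Ntalampekos, {\em Metric definition of quasiconformality and exceptional sets}, arXiv:2111.02918.

\bibitem[PR]{PR} F.~Przytycki and S.~Rohde, {\em Rigidity of holomorphic Collet--Eckmann repellers}, Ark. Mat. {\bf 37} (1999), 357--371.

\bibitem[R]{R} J.~Rivera-Letelier, {\em A connecting lemma for rational maps satisfying a no-growth condition}, Ergodic Theory Dynam. Systems {\bf 27} (2007).

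\bibitem[RS]{RS} J.~Rivera-Letelier and W.~Shen, {\em Statistical properties of one-dimensional maps under weak hyperbolicity assumptions}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 47} (2014); arXiv:1004.0230.

\bibitem[RYZ]{RYZ} P.~Roesch, Y.~Yin and J.~Zeng, {\em Rigidity of non-renormalizable Newton maps}, arXiv:1811.09978.

\bibitem[YZ]{YZ} Y.~Yin and Y.~Zhai, {\em No invariant line fields on Cantor Julia sets}, Forum Math. {\bf 22} (2010).

\bibitem[Z]{Z} Y.~Zhai, {\em Rigidity for rational maps with Cantor Julia sets}, Sci. China Ser. A {\bf 51} (2008).

\end{thebibliography}

\end{document}
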